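\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\pp}{\mathfrak p}
\newcommand{\nn}{\mathfrak n}
\newcommand{\mm}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathbf G}
\newcommand{\ee}{\mathsf e}
\newcommand{\ff}{\mathsf f}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{thmM}{Theorem M}
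\newtheorem*{thmMp}{Theorem M$'$}
\newtheorem*{corC}{Corollary C}

\title{Limiting measures of supersingularities over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting distribution of the normalised $p$-adic slopes of Hilbert modular forms as all the weights tend to infinity at proportional rates. The totally real field, the prime $p$ and the level prime to $p$ are arbitrary, and there is no hypothesis on residual Galois representations. The slopes at different primes above $p$ become independent, and each follows an explicit law. Over $\QQ$ this is Gouv\^ea's conjecture. At inert and ramified primes new laws appear. In parallel weight, Gouv\^ea's gap $(\frac1{p+1},\frac p{p+1})$ persists at every unramified prime and closes completely at every ramified prime.
\end{abstract}

\maketitle

\section{Introduction}

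\subsection{Motivation}
Let $p$ be a prime not dividing $N$. An eigenform in $S_k(\Gamma_0(N))$ has two $p$-stabilisations, whose slopes add up to $k-1$. Following \cite{Ars}, we call a slope divided by $k-1$ a \emph{supersingularity}. Gouv\^ea's computations \cite{Gou} led him to the following prediction.

\begin{conjecture}[Gouv\^ea]\label{conj}
As $k\to\infty$, the supersingularities of the $p$-oldforms of level $\Gamma_0(Np)$ become uniformly distributed on $[0,\frac1{p+1}]\cup[\frac p{p+1},1]$.
\end{conjecture}

Buzzard and Gee \cite{BG} present this as the $p$-adic counterpart of the equidistribution of Satake parameters for the Plancherel measure. The Plancherel measure of $\PGL_2$ over a local field depends only on the size of the residue field. In this article we find its $p$-adic counterpart over every $p$-adic field, and we show that it also depends on the ramification.

Let $F$ be a totally real field and let $\nn$ be an ideal prime to $p$. Fix $\overline\QQ_p\cong\CC$, so that the embeddings $\tau$ of $F$ are divided into sets $\Sigma_\pp$ indexed by the primes $\pp\mid p$. Let $\pi$ be a cuspidal representation of $\PGL_2(\mathbb A_F)$ of even weight $(k_\tau)$ with vectors of level $U_0(\nn)$. Let $\alpha_\pp(\pi)$ be the eigenvalue on these vectors of the double coset of $\mat\varpi001$, where $\varpi$ is a uniformiser at $\pp$. With $v_\pp(\varpi)=1$, the smaller supersingularity of $\pi$ at $\pp$ is
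\begin{equation}\label{eq:sigma}
\sigma_\pp(\pi)=\min\Bigl\{\frac12,\ \frac{v_\pp(\alpha_\pp(\pi))+\sum_{\tau\in\Sigma_\pp}(k_\tau-2)/2}{\sum_{\tau\in\Sigma_\pp}(k_\tau-1)}\Bigr\}.
\end{equation}
For $F=\QQ$ this is $\min\{\frac12,\frac{v_p(a_p)}{k-1}\}$. We count each $\pi$ with multiplicity $\dim\pi_{\rm fin}^{U_0(\nn)}$.

\subsection{Galois representations}
Earlier work on conjecture~\ref{conj} goes through the crystalline representations $V_{k,a}$ of the Galois group of $\QQ_p$. Berger--Li--Zhu \cite{BLZ} showed that the reduction $\overline V_{k,a}$ does not depend on $a$ when $v_p(a)>\lfloor\frac{k-2}{p-1}\rfloor$. Bergdall--Levin \cite{BL} lowered the bound to $\lfloor\frac{k-1}p\rfloor$. Arsovski came within a logarithm of $\frac{k-1}{p+1}$ and deduced the following.

\begin{theorem}[Arsovski \cite{Ars}]
Suppose that $p>3$ is $\Gamma_0(N)$-regular. Then the proportion of $p$-oldforms with supersingularity in $(\frac1{p+1},\frac p{p+1})$ tends to zero.
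\end{theorem}

Bergdall--Pollack \cite{BP} showed that the slopes of their ghost series follow Gouv\^ea's law. The proof of the ghost conjecture in the very generic case then gave the strongest result that we know of.

\begin{theorem}[Liu--Truong--Xiao--Zhao \cite{LTXZ}]
Let $p\geqslant11$, and let $\overline\rho$ be an absolutely irreducible modular residual representation that is reducible and very generic at $p$. Then Gouv\^ea's law holds for the eigenforms that lift $\overline\rho$.
\end{theorem}

See \cite{Wang} and \cite{BBL} for recent extensions and applications. Both theorems use the $p$-adic Langlands correspondence for $\GL_2(\QQ_p)$, which is not available for other local fields. For Hilbert modular forms there are computations \cite{Bir} and results near the boundary of weight space \cite{RZ}. We are not aware of a conjectural limit law at inert or ramified primes.

\subsection{Main results of this article}
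We consider a sequence of even weights $(k_\tau)$, indexed by a parameter $k\to\infty$, such that
\[
k_\tau/k\to\kappa_\tau\in(0,\infty)\quad\text{for every }\tau.
\]
Parallel weight $k$ is the basic example.

Let $\pp\mid p$ have ramification index $e$ and residue field $\FF_q$, with $q=p^f$. Divide $\Sigma_\pp$ into sets $\Sigma_j$ ($j\in\ZZ/f$) according to the induced embedding of $\FF_q$. Number them so that the embedding for $j+1$ is the $p$th power of the embedding for $j$. Let $m_j$ be the density of a sum of independent random variables that are uniform on the intervals $[-\kappa_\tau,\kappa_\tau]$, $\tau\in\Sigma_j$. Lemma~\ref{count} shows that
\begin{equation}\label{eq:density}
(q^2-1)\prod_{j\in\ZZ/f}\bigl(m_j(p\eta_{j+1}-\eta_j)-m_j(p\eta_{j+1}+\eta_j)\bigr)\,d\eta
\end{equation}
is a probability measure on $\RR_{\geqslant0}^{\ZZ/f}$. Let $\mu_\pp$ be its image under the map
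\[
\eta\longmapsto\frac12-\frac{(p-1)\sum_j\eta_j}{2\sum_{\tau\in\Sigma_\pp}\kappa_\tau}.
\]

\begin{thmM}
For every totally real field $F$, every prime $p$ and every level $\nn$ prime to $p$, the vectors $(\sigma_\pp(\pi))_{\pp\mid p}$ become equidistributed for the product measure $\prod_{\pp\mid p}\mu_\pp$ as $k\to\infty$.
\end{thmM}

\begin{corC}
Suppose that the weight is parallel.
\begin{enumerate}
\item If $F_\pp=\QQ_p$, then $\mu_\pp$ is uniform on $[0,\frac1{p+1}]$. In particular, conjecture~\ref{conj} holds for all $p$ and $N$.
\item The support of $\mu_\pp$ is $[0,\frac1{p+1}]$ if $\pp$ is unramified, and $[0,\frac12]$ if $\pp$ is ramified.
\item Let $F$ be quadratic. If $p$ is inert, then $\mu_\pp$ is the triangular law on $[0,\frac1{p+1}]$ with mode $\frac{p+1}{2(p^2+1)}$. If $p$ is ramified, then $\mu_\pp$ is the triangular law on $[0,\frac12]$ with mode $\frac1{p+1}$.
\end{enumerate}
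\end{corC}

Thus at a ramified prime of a real quadratic field, a limiting proportion $\frac{p-1}{p+1}$ of all eigenforms lies inside Gouv\^ea's gap. Theorem~M is a statement about proportions, and it does not bound the slope of any individual form.

The proof uses no Galois representations. The points of the Bruhat--Tits tree give a family of norms on the space of forms. For $h$ in a subspace of small codimension, we show that the logarithms of the norms of $h,T_\pp h,T_\pp^2h,\dots$ fit together into an almost convex function. There are three main steps.
\begin{itemize}
\item Convexity at a vertex comes from an overconvergent lift of the Lang map. The Lang map is used in this way in characteristic $p$ to filter $\GG(\FF_p)$-invariants \cite{BNP}, and we combine it with the trace map of Monsky--Washnitzer \cite{MW}.
\item Convexity along an edge uses the polynomial $\theta=x^py-xy^p$, as in \cite{Ars}, together with its twisted versions (see \cite{GJ}). At a ramified prime it also needs a descent for a pair of $\mathfrak{sl}_2$-triples, which was suggested by the dynamical Weyl group \cite{EV}.
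\item To pass from norms to eigenvalues we bound the congruences between eigenforms. This is a determinant argument in the style of \cite{BoP}, with Rankin--Selberg orthogonality as in \cite{DK}.
\end{itemize}
We treat all degrees $[F:\QQ]$ together by means of completed homology \cite{Eme} and distribution algebras \cite{ST}. Related tools are used in \cite{Fu} to bound multiplicities.

\subsection{Organization}
Section~\ref{secDef} (``\textsc{Definitions}'') sets up the norms and restates theorem~M. Section~\ref{secGen} (``\textsc{General results about $\GL_2(L)$-representations}'') contains the local estimates. Section~\ref{secPro} (``\textsc{Proofs}'') contains the global argument. Three elementary lemmas are postponed to section~\ref{secCom} (``\textsc{Combinatorics}''). The only earlier result that they use is lemma~\ref{haar}.

\section{Definitions}\label{secDef}

\subsection{Notation}
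Vector spaces are over $\CC_p$, whose ring of integers is $\OO$. All our finite-dimensional normed spaces have orthonormal bases. This property passes to subspaces and quotients, and two such norms on one space have a common orthogonal basis. Direct sums carry the maximum norm.

The positive constants $c,C$ and all implied constants are independent of $k$, and $k$ is always large. We write $x\lesssim y$ if $x\leqslant k^Cy$, and $x\approx y$ if $x\lesssim y\lesssim x$. By Kummer's theorem, a non-zero binomial coefficient $\binom rn$ with $0\leqslant r=O(k)$ has $p$-adic absolute value $\approx1$.

Fix $\pp\mid p$. Put $L=F_\pp$, $\beta=|\varpi|^{-1/2}$ and $K=\PGL_2(\OO_L)$. Let $I\subset K$ consist of the matrices that are lower triangular modulo $\varpi$. Put
\[
g_a=\mat1{[a]}01\quad(a\in\FF_q),\qquad g_\infty=\mat0{-1}10,\qquad w=\mat0\varpi10,
\]
where $[a]$ is the Teichm\"uller lift. Then $K=\bigsqcup_aIg_a$ and $KwK=\bigsqcup_ag_a^{-1}wK$, with $a$ running over $\mathbb P^1(\FF_q)$. Let
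\[
V=V_\pp=\bigotimes_{j\in\ZZ/f}V_j,\qquad V_j=\bigotimes_{\tau\in\Sigma_j}\Sym^{k_\tau-2}\otimes{\det}^{1-k_\tau/2}.
\]
We view $\Sym^r$ as the space of forms of degree $r$ in $X,Y$, with $(gv)(X,Y)=v((X,Y)g)$. Let $\|\cdot\|$ be the Gauss norm on $V$.

The group $\GG=\SL_2^{\ZZ/f}$ acts on $V$, its $j$th factor acting diagonally on $V_j$. The elements $g_a$ act through $\GG(\OO)$. For $\nu\in\ZZ^{\ZZ/f}$, let $V[\nu]$ be the weight space for the diagonal torus of $\GG$, and let $v_\nu$ be the component of $v$ in it. Put $\bar\nu=\sum_j\nu_j$. For rational $\rho\in[0,1]$ define
\begin{equation}
\|v\|_\rho=\max_\nu\beta^{\rho\bar\nu}\|v_\nu\|,\qquad\|v\|^K_\rho=\max_{g\in K}\|gv\|_\rho=\max_a\|g_av\|_\rho.
\end{equation}
If $\delta=\mat z00{z^{-1}}\in\GG$ with $|z|=\beta^\rho$, then $\|v\|_\rho=\|\delta v\|$. The norm $\|\cdot\|_\rho$ is $I$-invariant, and $\|wv\|_\rho=\|v\|_{1-\rho}$. The function $\rho\mapsto\log\|v\|^K_\rho$ is convex. We have $\|v\|_\rho^K\geqslant\|v\|$, because $g_\infty$ reverses weights.

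The usual invariant pairing on $\Sym^r$ pairs $X^{r-n}Y^n$ with $X^nY^{r-n}$ to give $(-1)^n\binom rn^{-1}$. It induces an invariant pairing on $V$ such that
\begin{equation}\label{eq:dual}
\sup_{u\neq0}\frac{|\langle u,v\rangle|}{\|u\|_\rho}\approx\|v\|_\rho.
\end{equation}

\subsection{Completed homology}\label{subHom}
Let $i\in\{0,1\}$ be the parity of $[F:\QQ]$. Let $B$ be a quaternion algebra over $F$ that is split at all finite places and at exactly $i$ real places. Let $\mathcal Y$ be the locally symmetric orbifold for $B^\times/F^\times$ of level $U_0(\nn)$. It is a finite set if $i=0$, and a Shimura or modular curve if $i=1$.

Put $K_p=\prod_\pp\PGL_2(\OO_{F_\pp})$, $\Lambda=\ZZ_p[[K_p]]$ and $W=\bigotimes_\pp V_\pp$. Let $H$ be the completed homology in degree $i$ of the $p$-power tower over $\mathcal Y$. It is a finitely generated $\Lambda$-module. It carries commuting actions of $\PGL_2(F\otimes\QQ_p)$ and of the Hecke operators $T_\mm$ for $\mm$ prime to $p\nn$. Put
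\[
S=\Hom_\Lambda(H,W).
\]
The Hecke operator $T=T_\pp$ acts on $S$ by
\begin{equation}\label{eq:T}
(Th)(x)=\sum_ag_a^{-1}w\,h(w^{-1}g_ax).
\end{equation}

The natural Hecke-equivariant map $H^i(\mathcal Y,W)\to S$ is an isomorphism; see \cite{Eme}, or the proof of lemma~\ref{norms}. By the theorems of Eichler--Shimura, Matsushima and Jacquet--Langlands, $S$ contains $S_{\rm cusp}=\bigoplus_\pi S_\pi$ with codimension $O(1)$. Here $\dim S_\pi=2^i\dim\pi_{\rm fin}^{U_0(\nn)}=O(1)$, and $T_\pp$ acts on $S_\pi$ by $\alpha_\pp(\pi)$.

For $\boldsymbol\rho=(\rho_\pp)$, give $W$ the tensor product of the norms $\|\cdot\|^K_{\rho_\pp}$. This norm is $K_p$-invariant. Give $S$ the norm $\|h\|_{\boldsymbol\rho}=\sup_{x\in H}\|h(x)\|_{\boldsymbol\rho}$. The supremum can be taken over a fixed finite set of generators $x_1,\dots,x_r$ of $H$. We write $\|\cdot\|_{\pp,\rho}$ for the norm with $\rho_\pp=\rho$ and with all other coordinates equal to $\frac12$. The norm $\|\cdot\|_{\pp,1/2}$ does not depend on $\pp$.

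Let $\tilde\mu_\pp$ be the image of \eqref{eq:density} under $\eta\mapsto(p-1)\sum_j\eta_j$, and let $\tilde\mu=\prod_\pp\tilde\mu_\pp$. Write $\beta_\pp$ for the number $\beta$ attached to $\pp$, and put
\[
t_\pp(\pi)=\tfrac1k\log_{\beta_\pp}|\alpha_\pp(\pi)|=-\tfrac2kv_\pp(\alpha_\pp(\pi))\in[-\infty,\infty).
\]
By \eqref{eq:sigma}, theorem~M follows from the next statement.

\begin{thmMp}
The vectors $(t_\pp(\pi))_{\pp\mid p}$ become equidistributed for $\tilde\mu$.
\end{thmMp}

\subsection{More notation}
For a weight $\nu$, define $\eta(\nu)\in\QQ^{\ZZ/f}$ by
\begin{equation}
\nu_j=p\eta_{j+1}-\eta_j,\qquad\text{that is,}\qquad\eta_j=\frac1{q-1}\sum_{l=0}^{f-1}p^l\nu_{j+l}.
\end{equation}
Let $\ee_j=\sum_{\tau\in\Sigma_j}X_\tau\partial/\partial Y_\tau$. For an integer $A\geqslant0$ put
\[
O_A=\bigoplus_\nu\bigl\{v\in V[\nu]:\ \ee_j^av=0\text{ for all }j\text{ and all integers }a\geqslant0\text{ with }a>\eta_j(\nu)-A\bigr\}.
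\]
These spaces decrease as $A$ grows. The definition makes sense for any representation of $\GG$. The irreducible representation $\Sym^s=\bigotimes_j\Sym^{s_j}$ has the basis $u^n=\prod_jX_j^{s_j-n_j}Y_j^{n_j}$, and there $O_A$ is spanned by the $u^n$ with
\begin{equation}\label{eq:old}
0\leqslant n_j\leqslant s_j,\qquad n_j\leqslant\eta_j(s-2n)-A\qquad\text{for all }j.
\end{equation}
We put $A_0=(f+1)q+1$ and $O=O_{A_0}$. An element of $O^{q+1}$ is written $y=(y_a)$, with $a\in\mathbb P^1(\FF_q)$.

For a matrix $g$, let $|g|$ be the largest absolute value of an entry. For $1\leqslant\lambda\in|\CC_p^\times|$, let $\BB_\lambda\subset\GG$ be the affinoid on which $|g_j|\leqslant\lambda$ for all $j$. Write $g_j=\mat{a_j}{b_j}{c_j}{d_j}$. The monomials that are divisible by no $a_jd_j$ form an orthogonal basis of the functions on $\BB_\lambda$, and a monomial of degree $n$ has norm $\lambda^n$. Truncation of a function always refers to this basis. The supremum norm on $\BB_\lambda$ is multiplicative, and we call the corresponding point the Gauss point.

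\section{General results about $\GL_2(L)$-representations}\label{secGen}

Let $\int$ be the invariant linear form on the polynomial functions on $\GG$ with $\int1=1$.

\begin{lemma}\label{haar}
\begin{enumerate}
\item If $b$ is a polynomial of degree at most $n$, then $|\int b|\leqslant(n+1)^{2f}\|b\|_{\BB_1}$. Hence $\int$ extends continuously to the functions on $\BB_\lambda$ for every $\lambda>1$.
\item For such a $b$ there is an integral polynomial $b'$ of degree at most $n$ with $|\int bb'|\geqslant\|b\|_{\BB_1}$.
\item There is a $\GG$-isomorphism from $V$ to a direct sum of representations $\Sym^s$ that changes Gauss norms by factors $\approx1$. The same holds for each $V_j$ as a representation of $\SL_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\SL_2$ we have $\int(ad)^l(bc)^m=(-1)^ml!\,m!/(l+m+1)!$, and every other monomial has integral zero. This gives (1).

The matrix coefficients $M^s_{lm}$ of $\Sym^s$ are integral polynomials of degree $\sum s_j$. By Schur orthogonality, $b$ is a linear combination of those with $\sum s_j\leqslant n$, with coefficients $\dim(\Sym^s)\int b(g)M^s_{ml}(g^{-1})$. This gives (2).

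The operators $\varepsilon^s_{lm}=\dim(\Sym^s)\int M^s_{ml}(g^{-1})\,g$ on $V$ form a system of matrix units, and they have norm $\lesssim1$ by (1). The map $v\mapsto\sum_{s,l}u^l\otimes\varepsilon^s_{0l}v$ is an isomorphism onto $\bigoplus_s\Sym^s\otimes\varepsilon^s_{00}V$, with inverse $u^l\otimes x\mapsto\varepsilon^s_{l0}x$. This gives (3).
\end{proof}

The isomorphism in (3) is equivariant, so it also preserves $\|\cdot\|_\rho$ and $\|\cdot\|_\rho^K$ up to factors $\approx1$.

The next lemma says that a vector whose norm grows slowly near a vertex has a dual vector whose norm grows just as slowly.

\begin{lemma}\label{lang}
There is a rational $\rho_0\in(0,\frac12)$, depending only on $L$, with the following property. Suppose that $\|v\|=1$ and $\|v\|^K_{\rho_0}\leqslant\beta^{\rho_0t}$, where $0\leqslant t=O(k)$. Then there is $v'\in V$ such that
\[
|\langle v,v'\rangle|\geqslant1,\qquad\|v'\|\lesssim1,\qquad\|v'\|^K_{\rho_0}\lesssim\beta^{\rho_0t}.
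\]
\end{lemma}

\begin{proof}
\emph{Step 1: a lift of the Lang map.}
Choose $\lambda_0>1$ with $|p|\lambda_0^{10p}<1$. For $g\in\SL_2$ with $|g|\leqslant\lambda_0$, define $\varphi(g)\in\SL_2$ by raising each entry to the $p$th power and then dividing the first row by the determinant. This determinant is a unit congruent to $1$, so $|\varphi(g)|=|g|^p$. Define
\[
\LL:\BB_{\lambda_0}\to\GG,\qquad\LL(g)_j=g_j\varphi(g_{j-1})^{-1}.
\]
Write $\LL^*dg=J\,dg$, where $dg$ is an invariant volume form. On $\BB_1$ the map $\LL$ reduces to the Lang map, which is \'etale. After decreasing $\lambda_0$, we may therefore assume that $J$ has no zeros.

For $1\leqslant\lambda<\lambda_0$ put $\XX_\lambda=\LL^{-1}(\BB_{\lambda^{p-1}})$. On $\XX_\lambda$ we have $|g_{j-1}|^p\leqslant\lambda^{p-1}|g_j|$ for all $j$. Hence
\[
\BB_{\lambda^{1/3}}\subset\XX_\lambda\subset\BB_\lambda.
\]
In particular $\XX_\lambda$ lies in the interior of $\BB_{\lambda_0}$. The map of affinoids $\LL:\XX_\lambda\to\BB_{\lambda^{p-1}}$ therefore has no relative boundary, so it is finite \cite[corollary~2.5.13]{Ber}. It is also \'etale.

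\emph{Step 2: the supremum norm on $\XX_\lambda$.}
Let $|z|=\lambda>1$ and $\delta=\mat z00{z^{-1}}$. We claim that the cosets $\BB_1\delta g_a$ lie in $\XX_\lambda$, and that every function on $\XX_\lambda$ attains its supremum on their union.

First take any point with $|g_j|=\lambda$ for all $j$. Write $g_j=o_j\delta o'_j$ with $o_j,o'_j$ integral, and let $(x_j,y_j)$ be the first row of $o'_j$. Up to an error with entries of absolute value less than $1$, the matrix $\LL(g)_j$ equals
\[
o_j\cdot\delta o'_j\varphi(o'_{j-1})^{-1}\delta^{-p}\cdot\varphi(o_{j-1})^{-1}.
\]
Only the upper right entry of the middle factor can exceed $\lambda^{p-1}$. So $g\in\XX_\lambda$ if and only if $|x_{j-1}^py_j-x_jy_{j-1}^p|\leqslant\lambda^{-2}$ for all $j$. By Hensel's lemma, this says that for some $a$ the points $(x_j:y_j)$ agree modulo $z^{-2}$ with the first rows of the components of $g_a$. That condition means $g\in\BB_1\delta g_a$.

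The supremum of a function on a fibre of $\LL$ is read off from the coefficients of its characteristic polynomial. So its supremum on $\XX_\lambda$ is attained above the Gauss point. It remains to show that a point $g$ above the Gauss point has $|g_j|=\lambda$ for all $j$.

Put $\gamma=\LL(g)$. For a matrix $x\in\SL_2$ with $|x|>1$, let $\bar x$ be the reduction of a multiple of $x$ of norm one. It has rank one, and $|xx'|<|x||x'|$ holds exactly when $\bar x\bar x'=0$. We have $|\gamma_j|=\lambda^{p-1}$, and the $\bar\gamma_j$ are independent generic matrices of rank one. In particular,
\begin{equation}\label{eq:generic}
\ker\bar\gamma_{j+1}\neq\mathrm{Frob}(\operatorname{im}\bar\gamma_j).
\end{equation}
Some $j$ has $|g_j|>1$. For any such $j$, the identity $\gamma_{j+1}\varphi(g_j)=g_{j+1}$ and the bound $|g_{j+1}|\leqslant\lambda$ force $\mathrm{Frob}(\operatorname{im}\bar g_j)=\ker\bar\gamma_{j+1}$. By \eqref{eq:generic}, $\operatorname{im}\bar g_j$ differs from $\operatorname{im}\bar\gamma_j=\ker\overline{\gamma_j^{-1}}$. Therefore
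\[
|g_{j-1}|^p=|\gamma_j^{-1}g_j|=\lambda^{p-1}|g_j|.
\]
Thus $|g_{j-1}|>1$, and by induction this equality holds for every $j$. Its only solution is $|g_j|=\lambda$ for all $j$. This proves the claim.

\emph{Step 3: duality.}
Fix $\lambda=\beta^{\rho_0}>1$ with $\lambda^6<\lambda_0$. Let $\Tr$ be the trace along $\LL$ on $\XX_{\lambda^6}\supset\BB_{\lambda^2}$. The trace on differential forms commutes with $d$, and $\int$ kills every $b$ for which $b\,dg$ is exact. So the continuous linear form $h\mapsto\int\Tr(h/J)$ kills all derivatives along invariant vector fields. Polynomials are dense among the functions on the Weierstrass domain $\XX_{\lambda^6}$. Hence there is a constant $c_0$ such that
\begin{equation}\label{eq:trace}
\textstyle\int\Tr(h/J)=c_0\int h.
\end{equation}
As $\LL$ is finite \'etale, there are finitely many functions $\psi_l,\psi_l^*$ on $\XX_{\lambda^6}$ such that $h=\sum_l\psi_l\,\LL^*\Tr(h\psi_l^*)$ for all $h$.

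Choose a coordinate $\ell$ on $V$ with $|\ell(v)|=1$, and put $h(g)=\ell(gv)$. Then $\|h\|_{\BB_1}=1$, and $\|h\|_{\XX_\lambda}\leqslant\lambda^t$ by step~2. Hence for some $l$ the function $b=\Tr(h\psi_l^*)$ satisfies
\[
\|b\|_{\BB_1}\geqslant c,\qquad\|b\|_{\BB_{\lambda^{p-1}}}\leqslant C\lambda^t.
\]
Its coefficients in degree $d$ are at most $C\lambda^{t-(p-1)d}$. Truncate $b$ in degree $n=\frac t{p-1}+C'\log k$ and apply lemma~\ref{haar}(2). If $C'$ is large, the tail is negligible by lemma~\ref{haar}(1). We obtain an integral polynomial $b'$ of degree at most $n$ with $|\int bb'|\geqslant c$.

Put $h'=\psi_l^*J\,\LL^*b'$. By \eqref{eq:trace}, after multiplying $h'$ by a constant we have
\[
\textstyle|\int hh'|\geqslant1,\qquad\|h'\|_{\BB_1}\leqslant C,\qquad\|h'\|_{\XX_\lambda}\lesssim\lambda^t.
\]
We also have $\|h'\|_{\BB_{\lambda^2}}\leqslant\exp(O(k))$. So a truncation in degree $O(k)$ changes $h'$ by at most $\exp(-k)$ on $\BB_\lambda$, and it preserves the three bounds. We may thus take $h'$ to be a polynomial of degree $O(k)$.

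Define $v'$ by $\langle u,v'\rangle=\int\ell(gu)h'(g)$ for all $u\in V$. For $g'\in\{1\}\cup\{\delta g_a\}$, the right invariance of $\int$ and lemma~\ref{haar}(1) give
\[
|\langle u,v'\rangle|\lesssim\|g'u\|\,\|h'\|_{\BB_1g'}.
\]
The required bounds on $v'$ follow from \eqref{eq:dual} and the inclusions $\BB_1\delta g_a\subset\XX_\lambda$.
\end{proof}

Fix a decomposition of $V$ as in lemma~\ref{haar}(3). Let $\mathrm{pr}:V\to O$ be the projection that kills the monomials $u^n$ outside $O$. Define
\[
\jmath:V\to O^{q+1},\qquad\jmath(v)=(\mathrm{pr}(g_av))_a.
\]
This map records some Taylor coefficients of $v$ at the $q+1$ Teichm\"uller points. It satisfies $\|\jmath v\|_\rho\lesssim\|v\|_\rho^K$.

\begin{lemma}\label{section}
The map $\jmath$ has a linear section $\iota$ with the following properties.
\begin{enumerate}
\item For $0\leqslant\rho\leqslant1$ we have $\|\iota y\|^K_\rho\approx\|y\|_\rho$.
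\item If $\frac14\leqslant\rho\leqslant1$, $A\geqslant A_0$ and $y\in O_A^{q+1}$, then $\|g_a\iota y-y_a\|_\rho\lesssim\exp(-cA)\|y\|_\rho$ for all $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may work in one summand $\Sym^s$. For $1\leqslant l\leqslant f$ put
\[
\theta_{j,l}=X_{j-l}^{p^l}Y_j-Y_{j-l}^{p^l}X_j.
\]
After we set all the variables $X$ equal to $1$, each $g_b\theta_{j,l}$ is the sum of $\pm Y_j$, a linear term divisible by $p$, and integral terms of higher degree.

Let $u^n\in O$ and $a\in\mathbb P^1(\FF_q)$. By lemma~\ref{flow}, there is a product $\prod\theta_{j,l}^{n_{j,l}}$ with $\sum_ln_{j,l}=n_j$ whose degree in $(X_j,Y_j)$ is at most $s_j$ for every $j$, and at most $s_{j_0}-q$ for some $j_0$. Multiply it by $\prod_{b\neq a}g_b^{-1}Y_{j_0}$ and by powers of the $g_a^{-1}X_j$ to obtain an integral element $v_{a,n}\in\Sym^s$.

Expand $g_bv_{a,n}$ as a product. In each factor, choosing a term other than the main one moves the exponent by a bounded amount. It also lowers $\|\cdot\|_\rho$ by a fixed factor when $\rho\geqslant\frac14$. We get three facts.
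\begin{itemize}
\item The coefficient of $u^n$ is a unit if $b=a$, and zero otherwise.
\item All coefficients are integral, and only monomials $u^{n'}$ with $\sum n'_j\geqslant\sum n_j$ occur.
\item For $\rho\geqslant\frac14$, the term in $u^{n'}$ has norm at most $\exp(-c|n'-n|)\|u^n\|_\rho$.
\end{itemize}
So the matrix of the vectors $\jmath(v_{a,n})$ can be inverted by a geometric series, and its inverse inherits the last two properties. This defines $\iota$, with image spanned by the $v_{a,n}$.

The second fact gives (1). For (2), note that $g_a\iota y-y_a$ involves only monomials outside $O$. By \eqref{eq:old}, their exponents are at distance at least $(A-A_0)/3$ from the exponents that occur in $y$. The third fact now gives the bound.
\end{proof}

From now on, $A=\lceil k^{2/3}\rceil$.

\begin{lemma}\label{iwahori}
Let $\rho\in\{\frac12,\frac34\}$, $g\in I$ and $v\in O_{4A}$. For the norm $\|\cdot\|_\rho$, the distance from $gv$ to $O_{2A}$ is at most $\exp(-cA)\|v\|_\rho$.
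\end{lemma}

\begin{proof}
Write $\|\cdot\|_\rho=\|\delta\,\cdot\|$. At each $\tau\in\Sigma_j$ we have $\delta\tau(g)\delta^{-1}=d_j(1+x_\tau)$. Here $d_j$ is a diagonal matrix of roots of unity that depends only on $j$, and $|x_\tau|\leqslant\beta^{-1/2}$. Both $\delta$ and $(d_j)$ preserve all the spaces $O_{A'}$, and the determinant twist acts by a unit.

By Taylor's formula, $(1+x_\tau)_\tau$ acts on polynomials as $\sum_mD_m$, where $D_m$ has norm at most $\beta^{-m/2}$. The operator $D_m$ is a sum of terms that are products of $m$ variables and $m$ partial derivatives. Such a term changes each $\nu_j$, and hence each $\eta_j(\nu)$, by at most $2m$. It is killed by $(\operatorname{ad}\ee_j)^{2m+1}$. Thus $D_mO_{4A}\subset O_{2A}$ for $m\leqslant A/2$, and the remaining terms are small enough.
\end{proof}

\begin{lemma}\label{pairing}
For every non-zero $x\in O_{2A}\cap V[\nu]$ there is a non-zero $y\in O_A\cap V[\nu]$ such that, for all $\rho$,
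\[
|\langle wx,y\rangle|\geqslant k^{-Ck/A}\|x\|_\rho\|y\|_{1-\rho}.
\]
\end{lemma}

\begin{proof}
The product $\|x\|_\rho\|y\|_{1-\rho}$ equals $\|wx\|\,\|y\|$. The assertion is a lower bound for the map $x\mapsto\langle wx,\cdot\rangle$ from $O_{2A}\cap V[\nu]$ to the dual of $O_A\cap V[\nu]$. This map is a tensor product over $j$, and lower bounds multiply under tensor products. So it is enough to treat one factor $V_j$.

In $V_j[\nu_j]$ the two spaces are $\ker\ee_j^a$ and $\ker\ee_j^b$, with $1\leqslant a=O(k)$ and $b=a+A$. The first is non-zero, so $\nu_j+a>0$. The annihilator of the second is the image of $\ee_j^b$. The operator $w^{-1}\ee_jw$ is a scalar multiple of
\[
\ff'=\sum_{\tau\in\Sigma_j}z_\tau Y_\tau\,\partial/\partial X_\tau,
\]
where $z_\tau=\tau_0(\varpi)/\tau(\varpi)$ for a fixed $\tau_0\in\Sigma_j$. The $z_\tau$ are units. By \eqref{eq:dual}, we have to bound from below the distance from $x$ to $\ff'^{\,b}V_j[\nu_j+2b]$.

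Write $x=\ff'^{(b)}y'+x'$ with $\|x'\|<\|x\|$, where the exponent $(b)$ denotes a divided power. Divided powers are integral, so $\|y'\|\geqslant\|x\|$. Since $\ee_j^{(a)}x=0$, lemma~\ref{descent} gives
\[
\|x'\|\geqslant\|\ee_j^{(a)}\ff'^{(b)}y'\|\geqslant k^{-C(1+a/A)}\|x\|.\qedhere
\]
\end{proof}

Put
\[
V^\circ=\iota(O_{4A}^{q+1})\cap(\ker\jmath)^\perp.
\]
By lemma~\ref{count}, this subspace has codimension $O(k^{-1/3}\dim V)$ in $V$.

\begin{lemma}\label{convex}
\begin{enumerate}
\item If $u\in V^\circ$ and $u=\sum_ag_a^{-1}u_a$ with $u_a\in V$, then
\[
\|u\|^2\lesssim\|u\|^K_{1/2}\max_a\|u_a\|_{1/2}.
\]
\item Let $M\neq0$ be the $\OO[K]$-module generated by finitely many elements of $V^\circ$, and put $\|M\|_\rho=\max_{v\in M}\|v\|_\rho$. Let $\rho\in\{\frac12,\frac34\}$. If $v_a\in M$ and $\max_a\|v_a\|_\rho=\|M\|_\rho$, then
\[
\Bigl\|\sum_ag_a^{-1}wv_a\Bigr\|\cdot\|M\|_{2\rho-1}\geqslant\exp(-\sqrt k)\,\|M\|_\rho^2.
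\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Assume that $\|u\|=1$ and write $\|u\|^K_{1/2}=\beta^{t/2}$. By convexity, $\|u\|^K_{\rho_0}\leqslant\beta^{\rho_0t}$. Take $v'$ from lemma~\ref{lang} and put $y=\jmath v'$. Since $u$ is orthogonal to $\ker\jmath$, we have $|\langle u,\iota y\rangle|\geqslant1$.

Write $y=y'+y''$, where $y''$ collects the weights with $\bar\nu>t+C'\log k$. The bound on $\|y\|_{\rho_0}$ makes $\|y''\|$ smaller than any prescribed power of $1/k$, once $C'$ is large. Hence $|\langle u,\iota y'\rangle|\geqslant1$. From $\|y'\|\lesssim1$ we get $\|\iota y'\|^K_{1/2}\lesssim\beta^{t/2}$. Therefore
\[
1\leqslant\Bigl|\sum_a\langle u_a,g_a\iota y'\rangle\Bigr|\lesssim\beta^{t/2}\max_a\|u_a\|_{1/2}.
\]

(2) Assume that $\|M\|_\rho=1$. By lemmas~\ref{section} and~\ref{iwahori}, every element of $M$ lies within $\exp(-cA)$ of $O_{2A}$ for $\|\cdot\|_\rho$. Choose $b$ and $\nu$ with $\|(v_b)_\nu\|_\rho=1$. Then
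\[
\|M\|_{2\rho-1}\geqslant\|(v_b)_\nu\|_{2\rho-1}=\beta^{-(1-\rho)\bar\nu}.
\]
Approximate $(v_b)_\nu$ by an element $x\in O_{2A}\cap V[\nu]$. Take $y$ from lemma~\ref{pairing}, with $\|y\|_{1-\rho}=1$. Let $v'$ be the image under $\iota$ of the tuple with $y$ in position $b$ and zero elsewhere. Put $u=\sum_ag_a^{-1}wv_a$.

By lemma~\ref{section}(2) for the norm $\|\cdot\|_{1-\rho}$, the number $\langle u,v'\rangle=\sum_a\langle wv_a,g_av'\rangle$ differs from $\langle wx,y\rangle$ by $\lesssim\exp(-cA)$. Hence
\[
|\langle u,v'\rangle|\geqslant\exp(-Ck^{1/3}\log k).
\]
On the other hand, $\|v'\|\lesssim\|y\|=\beta^{-(1-\rho)\bar\nu}\leqslant\|M\|_{2\rho-1}$. Now apply \eqref{eq:dual}.
\end{proof}

\section{Proofs}\label{secPro}

The next three subsections establish three properties of $S$, from which we then deduce theorem~M$'$.

\subsection{The norms of the iterates of $T_\pp$ are almost log-convex}
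Let $S^\circ$ consist of the $h\in S$ such that $h(x_1),\dots,h(x_r)$ all lie in $\bigotimes_\pp V_\pp^\circ$. It has codimension $O(k^{-1/3}\dim W)$. Fix $\pp$ and put $N_\rho(h)=\log_\beta\|h\|_{\pp,\rho}$.

\begin{lemma}\label{growth}
If $h\neq0$ and $h,Th\in S^\circ$, then $Th\neq0$ and
\begin{align}
N_0(h)+N_0(Th)&\geqslant2N_{1/2}(h)-O(\sqrt k),\label{G1}\\
N_{1/2}(h)+N_{1/2}(Th)&\geqslant2N_0(Th)-O(\sqrt k),\label{G2}\\
N_{1/2}(h)+N_0(Th)&\geqslant2N_{3/4}(h)-O(\sqrt k).\label{G3}
\end{align}
\end{lemma}

\begin{proof}
Choose an orthonormal basis of $\bigotimes_{\pp'\neq\pp}V_{\pp'}$ for the tensor product of the norms $\|\cdot\|^K_{1/2}$. Each value of $h$ then has components in $V$. Let $M$ be the $\OO$-span of all components of all values of $h$. As an $\OO[K]$-module it is generated by the components of the $h(x_l)$, which lie in $V^\circ$. We have $\|M\|_\rho=\|h\|_{\pp,\rho}$. By \eqref{eq:T}, each component of a value of $Th$ has the form $\sum_ag_a^{-1}wv_a$ with $v_a\in M$.

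For $\rho\in\{\frac12,\frac34\}$, choose $x\in H$ and a component $v_0$ of $h(x)$ with $\|v_0\|_\rho=\|M\|_\rho$. Apply lemma~\ref{convex}(2) to the same component of $(Th)(wx)$. This gives $Th\neq0$, \eqref{G1} and \eqref{G3}. For \eqref{G2}, apply lemma~\ref{convex}(1) to a component of largest Gauss norm among those of the $(Th)(x_l)$.
\end{proof}

\subsection{The norms on $S$ are distributed like the norms on $W$}
Let $Z$ be a space with a family of norms $\|\cdot\|_{\boldsymbol\rho}$. Let $Q=\prod_\pp[t_\pp,t'_\pp]$ be a box, where infinite endpoints are allowed. Let $n(Z,Q)$ be the largest dimension of a subspace of $Z$ on which, for all $\pp$,
\begin{equation}\label{eq:box}
\|h\|_{\pp,0}\leqslant\beta_\pp^{-kt_\pp/2}\|h\|_{\pp,1/2},\qquad\|h\|_{\pp,3/4}\leqslant\beta_\pp^{kt'_\pp/4}\|h\|_{\pp,1/2}.
\end{equation}
An infinite endpoint imposes no condition. Clearly $n(Z\oplus Z',Q)\geqslant n(Z,Q)+n(Z',Q)$.

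\begin{lemma}\label{norms}
The ratio $\dim S/\dim W$ has a positive limit, and
\[
\limsup n(S,Q)/\dim S\leqslant\tilde\mu(Q).
\]
\end{lemma}

\begin{proof}
Write $Z\sim Z'$ if $Z$ and $Z'$ have subspaces of codimension $o(\dim W)$ that are isomorphic by a map changing all the norms by factors $\approx1$. Then $n(Z,Q)\leqslant n(Z',Q')+o(\dim W)$ for every fixed box $Q'$ that is a neighbourhood of $Q$. Since $\tilde\mu$ is absolutely continuous, such enlargements of $Q$ do no harm.

\emph{The space $W$.}
By lemmas~\ref{section} and~\ref{count}, $W\sim\bigotimes_\pp O_\pp^{q_\pp+1}$. The latter space is an orthogonal sum of weight spaces for all the norms. A weight vector satisfies \eqref{eq:box} exactly when $(\bar\nu_\pp/k)_\pp\in Q$. If a vector satisfies \eqref{eq:box}, then so does any of its weight components that is largest for $\|\cdot\|_{\pp,1/2}$. So for this space $n(\cdot,Q)$ is the total dimension of the weight spaces with $(\bar\nu_\pp/k)_\pp\in Q$. By lemma~\ref{count},
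\begin{equation}\label{eq:W}
n(W,Q)/\dim W\to\tilde\mu(Q).
\end{equation}
The same holds for the representation $W_-$ obtained by lowering one weight $k_{\tau_0}$ by a fixed even integer $d_0$.

\emph{Stabilisers.}
Let $\Gamma\subset K_p$ be the isotropy group of a point of $\mathcal Y$. It is finite, and it embeds in $\PGL_2(\CC_p)$ through every $\tau$. Its non-trivial elements have bounded trace on $W$, so $\dim W^\Gamma=\dim W/|\Gamma|+O(1)$.

For large $d_0$, interpolation along a free orbit in $\mathbb P^1$ gives forms $P_1,\dots,P_{|\Gamma|}$ of degree $d_0$ in $X_{\tau_0},Y_{\tau_0}$ with $P=\det(\gamma P_l)_{\gamma,l}\neq0$. Consider the map
\[
W_-\to(W^\Gamma)^{|\Gamma|},\qquad v\mapsto\Bigl(\sum_{\gamma\in\Gamma}\gamma(P_lv)\Bigr)_l.
\]
By Cramer's rule, $Pv$ is a combination of the entries of the image, with fixed polynomials as coefficients. Each of our norms is a maximum of finitely many multiplicative norms. So the map changes all the norms by bounded factors, and $(W^\Gamma)^{|\Gamma|}\sim W_-$.

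\emph{The case $i=0$.}
Here $S=\bigoplus_{y\in\mathcal Y}W^{\Gamma_y}$. So $S^N\sim W_-^b$ for some positive integers $N,b$.

\emph{The case $i=1$.}
Triangulate $\mathcal Y$, or its Borel--Serre compactification if $F=\QQ$, with the elliptic points among the vertices. Completed homology is computed by a complex $C_2\to C_1\to C_0$, where $C_l=\bigoplus_{\dim\Delta=l}\ZZ_p[[K_p/\Gamma_\Delta]]$. By strong approximation, $H_0(C_\bullet)$ is the permutation module on a finite set of connected components. The dual triangulation shows that the cokernel of the $\Lambda$-dual of $C_2\to C_1$ is a quotient of such a module. An open subgroup acts trivially on both modules.

The distribution algebra $D(K_p,\QQ_p)$ is flat over $\Lambda[1/p]$ by \cite[theorem~5.2]{ST}. Let $\DD$ be its localisation at the Casimir element, which is central. Tensoring with $\DD$ kills the two modules above. Thus $\DD\otimes C_\bullet$ is a complex of projective modules whose first map is split injective and whose second map is split surjective. Its middle homology is $\DD\otimes H$, so
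\begin{equation}\label{eq:split}
\DD\otimes(H\oplus C_0\oplus C_2)\cong\DD\otimes C_1.
\end{equation}
The Casimir element acts on $W$ by $\frac18\sum_\tau k_\tau(k_\tau-2)$, which has absolute value $\approx1$. So $\DD$ acts on $W$, and it follows that $H^1(\mathcal Y,W)=S$.

Take a small open normal uniform subgroup of $K_p$, with ordered generators $\gamma_l$. Each $\gamma_l-1$ has operator norm at most $|p|$ on $W$, for all $k$ and all $\boldsymbol\rho$. A distribution is a finite sum of translates of power series in the $\gamma_l-1$ that converge on the open unit polydisc. Hence each fixed element of $\DD$ has operator norm $\lesssim1$ on $W$. Applying $\Hom_\DD(\cdot,W)$ to \eqref{eq:split} now gives
\[
S\oplus\bigoplus_{\dim\Delta\neq1}W^{\Gamma_\Delta}\sim\bigoplus_{\dim\Delta=1}W^{\Gamma_\Delta}.
\]

In both cases we obtain $S^N\oplus W_-^a\sim W_-^b$ for fixed integers $N>0$ and $a,b\geqslant0$. Here $(b-a)/N=(-1)^i\chi(\mathcal Y)>0$, where $\chi$ is the orbifold Euler characteristic. The lemma follows from \eqref{eq:W} and the superadditivity of $n(\cdot,Q)$.
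\end{proof}

\subsection{The eigenspaces are not too far from orthogonal}
In this subsection $\|\cdot\|$ is the norm on $S$ with $\boldsymbol\rho=0$. For $h=\sum h_\pi\in S_{\rm cusp}$ put $\|h\|'=\max_\pi\|h_\pi\|$, so that $\|h\|'\geqslant\|h\|$.

\begin{lemma}\label{orth}
There is a subspace $S'\subset S_{\rm cusp}$ of codimension $O(\dim S/\log k)$ on which $\|h\|'\leqslant\exp(k\log^2k)\|h\|$.
\end{lemma}

\begin{proof}
Let $\pi_1,\dots,\pi_d$ be the representations that occur in $S_{\rm cusp}$, so that $d=O(k^{[F:\QQ]})$. All ideals below are prime to $p\nn$. Write the eigenvalue of $T_\mm$ on $S_\pi$ as $\alpha_\mm(\pi)=(\mathrm N\mm)^{1/2}\lambda_\pi(\mm)$. The numbers $\lambda_\pi(\mm)$ are real.

Fix a smooth function $\phi\geqslant0$ on $[0,\infty)$ that is supported in $[0,1]$ and equals $1$ near $0$. Consider the matrix
\[
G_{\pi,\pi'}=\sum_{\mathfrak a,\mm}\lambda_\pi(\mm)\lambda_{\pi'}(\mm)\,\phi\bigl(\mathrm N(\mathfrak a^2\mm)/R\bigr).
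\]
The terms with $\mm=(1)$ show that $G_{\pi,\pi}\geqslant cR^{1/2}$. The Dirichlet series behind this sum is the partial Rankin--Selberg $L$-function $L(s,\pi\times\pi')$. For $\pi\neq\pi'$ it is entire, and on the line $\operatorname{Re}s=\frac14$ the convexity bound makes it $O((k(1+|s|))^C)$. Mellin inversion gives $G_{\pi,\pi'}=O(k^CR^{1/4})$.

So $G$ is diagonally dominant, and hence invertible, when $R$ is a large enough power of $k$. There are therefore ideals $\mm_1,\dots,\mm_d$ of norm $k^{O(1)}$ such that
\[
E=\det(\alpha_{\mm_l}(\pi_{l'}))_{l,l'}\neq0.
\]

We use two facts from \cite[section~2]{Shi}. The number $(\mathrm N\mm)^{\max k_\tau}\alpha_\mm(\pi)$ is an algebraic integer. Its Galois conjugates come from forms of the same level with permuted weights. Hence $E^2$ lies in the Galois closure of $F$. Since $|\alpha_\mm|_\infty\leqslant(\mathrm N\mm)^2$, some multiple of $E^2$ by an integer prime to $p$ is an algebraic integer all of whose conjugates are at most $\exp(O(dk\log k))$. Taking the norm to $\QQ$ gives
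\[
-\log|E|_p=O(dk\log k).
\]

Row reduction over $\OO$ produces $\OO$-linear combinations $T^{(l)}$ of the $T_{\mm_{l'}}$ such that $T^{(l)}$ kills $S_{\pi_1},\dots,S_{\pi_{l-1}}$. If $\epsilon_l$ is the eigenvalue of $T^{(l)}$ on $S_{\pi_l}$, then $\prod_l|\epsilon_l|=|E|_p$.

Let $M_l$ be the unit ball of $S_{\pi_1}\oplus\dots\oplus S_{\pi_l}$. The operator $T^{(l)}$ maps $M_l$ into $M_l\cap S_{\pi_l}$. So $\epsilon_l$ kills the quotient of $M_l/M_{l-1}$ by the image of $M_l\cap S_{\pi_l}$. It follows that the determinant of the inclusion of the unit ball of $\|\cdot\|'$ in the unit ball of $\|\cdot\|$ has absolute value at least
\[
\prod_l|\epsilon_l|^{\dim S_{\pi_l}}\geqslant\exp(-O(dk\log k)).
\]
On a common orthogonal basis, the numbers $\log(\|h\|'/\|h\|)$ are thus non-negative with sum $O(dk\log k)$. At most $O(d/\log k)$ of them exceed $k\log^2k$. Let $S'$ be the span of the other basis vectors.
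\end{proof}

\begin{proof}[Proof of theorem M$'$, and hence of theorem M]
Fix a box $Q=\prod_\pp[t_\pp,t'_\pp]$. Let $S_Q$ be the sum of the $S_\pi$ with $(t_\pp(\pi))_\pp\in Q$. If $t_\pp>-\infty$, then $T_\pp$ is invertible on $S_Q$.

Put $m=\lceil\log^3k\rceil$. Let $Z$ consist of the $h\in S_Q\cap S'$ such that, for every $\pp$, we have $T_\pp^lh\in S^\circ$ for $0\leqslant l\leqslant m$, and also for $-m\leqslant l<0$ if $t_\pp>-\infty$. Then $Z$ has codimension $o(\dim S)$ in $S_Q$.

Fix $\pp$ and a non-zero $h\in Z$, and put
\[
d_{2l}=N_{1/2}(T^lh)-N_0(T^lh),\qquad d_{2l+1}=N_0(T^{l+1}h)-N_{1/2}(T^lh).
\]
By \eqref{G1} and \eqref{G2}, $d_{l+1}\geqslant d_l-O(\sqrt k)$. All the norms $\|\cdot\|_{\boldsymbol\rho}$ agree up to factors $\exp(O(k))$. In particular, $d_0=O(k)$.

Suppose that $t'_\pp<\infty$. We have $\|T^mh\|\leqslant\beta^{mkt'_\pp}\|h\|'$, so lemma~\ref{orth} gives
\[
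d_0+\dots+d_{2m-1}\leqslant mkt'_\pp+O(k\log^2k).
\]
Hence $d_1\leqslant kt'_\pp/2+o(k)$. By \eqref{G3},
\[
N_{3/4}(h)-N_{1/2}(h)\leqslant kt'_\pp/4+o(k).
\]
Suppose that $t_\pp>-\infty$. The same argument for $T^{-m}h$ gives
\[
d_{-2m}+\dots+d_{-1}\geqslant mkt_\pp-O(k\log^2k).
\]
Hence
\[
N_{1/2}(h)-N_0(h)=d_0\geqslant kt_\pp/2-o(k).
\]

These estimates are uniform in $h$. So $Z$ satisfies \eqref{eq:box} for every fixed box that is a neighbourhood of $Q$. By lemma~\ref{norms},
\[
\limsup\dim S_Q/\dim S\leqslant\tilde\mu(Q).
\]
The whole space is covered by $Q$ and finitely many other boxes, with overlaps of measure zero. The same inequality holds for each of these boxes, and $\dim S_{\rm cusp}/\dim S\to1$. Hence $\dim S_Q/\dim S\to\tilde\mu(Q)$.
\end{proof}

\begin{proof}[Proof that theorem M implies corollary C]
Take all $\kappa_\tau=1$, so that $\mu_\pp$ is the law of
\[
\sigma=\frac12-\frac{p-1}{2ef}\sum_j\eta_j.
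\]

If $e=1$, then \eqref{eq:density} is the uniform measure on the polytope
\[
|p\eta_{j+1}-\eta_j|\leqslant1\leqslant p\eta_{j+1}+\eta_j\qquad(j\in\ZZ/f).
\]
Summing these inequalities gives $0\leqslant\sigma\leqslant\frac1{p+1}$. The points with all $\eta_j$ equal to one number in $(\frac1{p+1},\frac1{p-1})$ are interior, so the support is the whole interval. For $f=1$ the law is uniform. For $f=2$ the polytope is a quadrilateral. At its vertices $\sigma$ takes the values $0$ and $\frac1{p+1}$ once each, and the value $\frac{p+1}{2(p^2+1)}$ twice. So the law is triangular.

If $e\geqslant2$, then $m_j$ is even, continuous and strictly decreasing on $[0,e]$. So the density \eqref{eq:density} is positive at the points with all $\eta_j$ equal to one number in $(0,\frac e{p-1})$. These points give every $\sigma\in(0,\frac12)$. For $e=2$ and $f=1$ the density is $\frac{p^2-1}4\min\{2\eta,\,2-(p-1)\eta\}$ on $[0,\frac2{p-1}]$. Its peak is at $\eta=\frac2{p+1}$, where $\sigma=\frac1{p+1}$.
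\end{proof}

\section{Combinatorics}\label{secCom}

\begin{lemma}\label{flow}
Suppose that $s$ and $n$ satisfy \eqref{eq:old} with $A_0$ in place of $A$. Then there are integers $n_{j,l}\geqslant0$, for $j\in\ZZ/f$ and $1\leqslant l\leqslant f$, such that for all $j$
\[
\sum_ln_{j,l}=n_j,\qquad n_j+\sum_lp^ln_{j+l,l}\leqslant s_j.
\]
Moreover, for some $j$ the inequality holds with $s_j-q$ in place of $s_j$.
\end{lemma}

\begin{proof}
Put $c_j=\max\{0,s_j-n_j-(f+1)q\}$ and $\eta'=\eta(c-n)$. Then $\eta'_j\geqslant\eta_j(s-2n)-(f+1)q>n_j$. Some $c_j$ is positive, because $\sum_j(c_j-n_j)=(p-1)\sum_j\eta'_j>0$.

Put $\xi_j=c_j/(p\eta'_{j+1})$. The equation that defines $\eta'$ becomes
\begin{equation}\label{eq:flow}
\eta'_j=n_j+p(1-\xi_j)\eta'_{j+1},
\end{equation}
so $0\leqslant\xi_j<1$. For every $l\geqslant1$ put
\[
x_{j,l}=n_j(1-\xi_{j-1})\cdots(1-\xi_{j-l+1})\,\xi_{j-l}.
\]
Since some $\xi_j$ is positive, $\sum_lx_{j,l}=n_j$. Iterating \eqref{eq:flow} from the index $j+1$ and multiplying by $p\xi_j$ gives $\sum_lp^lx_{j+l,l}\leqslant c_j$.

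Now add together the $x_{j,l}$ whose indices $l$ are congruent modulo $f$, and assign each sum to the representative in $\{1,\dots,f\}$. This preserves the equality and the inequality. Round each resulting number up or down to an integer $n_{j,l}$, keeping the sums over $l$ fixed. If $c_j=0$, then $\sum_lp^ln_{j+l,l}=0$. If $c_j>0$, then this sum is at most $c_j+fq=s_j-n_j-q$.
\end{proof}

\begin{lemma}\label{count}
For $1\leqslant A'\leqslant k$ we have
\[
(q+1)\dim O_{A'}=(1+O(A'/k))\dim V.
\]
The measure \eqref{eq:density} has mass one, and the distribution of $\bar\nu/k$ on $O$ converges to $\tilde\mu_\pp$.
\end{lemma}

\begin{proof}
In a summand $\Sym^s$, the number of solutions of \eqref{eq:old} with margin $A'$ differs by $O(A'k^{f-1})$ from the volume of the polytope with margin $0$. In the coordinates $\eta=\eta(s-2n)$, this polytope is given by $|p\eta_{j+1}-\eta_j|\leqslant s_j\leqslant p\eta_{j+1}+\eta_j$. It lies in the positive orthant, and there its indicator function agrees almost everywhere with
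\[
\prod_j\bigl(\mathbf 1_{|p\eta_{j+1}-\eta_j|\leqslant s_j}-\mathbf 1_{|p\eta_{j+1}+\eta_j|\leqslant s_j}\bigr).
\]
This product is even in each variable. For signs $\epsilon_j=\pm1$, the determinant of the map $\eta\mapsto(p\eta_{j+1}-\epsilon_j\eta_j)_j$ has absolute value $q-\prod\epsilon_j$. So the volume in the coordinates $\eta$ is
\[
2^{-f}\sum_\epsilon\frac{\prod\epsilon_j\prod(2s_j)}{q-\prod\epsilon_j}=\frac{\prod(2s_j)}{q^2-1}.
\]
Since $dn=2^{-f}(q-1)\,d\eta$, the volume in the coordinates $n$ is $\prod s_j/(q+1)$. There are $O(k^{(e-1)f})$ summands, and $\dim V$ has order $k^{ef}$. This proves the first assertion.

By the theory of $\mathfrak{sl}_2$,
\[
\dim(O\cap V[\nu])=\prod_j\max\{0,\ \dim V_j[\nu_j]-\dim V_j[\nu_j+2a_j]\},
\]
where $a_j=\max\{0,\lfloor\eta_j(\nu)\rfloor-A_0+1\}$. For even $\nu_j$ with $\nu_j/k\to x$, the ratio $\frac k2\dim V_j[\nu_j]/\dim V_j$ is bounded, and it tends to $m_j(x)$ at every point of continuity. We have $\nu_j+2\eta_j=p\eta_{j+1}+\eta_j$, and $m_j$ is even and non-increasing on $[0,\infty)$.

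Give each point $\eta(\nu)/k$ the mass $(q+1)\dim(O\cap V[\nu])/\dim V$. The resulting measures are Riemann sums, and since $d\nu=(q-1)\,d\eta$ they converge to \eqref{eq:density}. By the first assertion their total mass tends to one. Finally, $\bar\nu=(p-1)\sum_j\eta_j(\nu)$.
\end{proof}

For the last lemma, fix $j$ and units $z_\tau\in\OO^\times$ for $\tau\in\Sigma_j$. Define operators on $V_j$ by
\[
\ee=\sum X_\tau\frac\partial{\partial Y_\tau},\quad\ff=\sum Y_\tau\frac\partial{\partial X_\tau},\quad\ee'=\sum z_\tau^{-1}X_\tau\frac\partial{\partial Y_\tau},\quad\ff'=\sum z_\tau Y_\tau\frac\partial{\partial X_\tau}.
\]

\begin{lemma}\label{descent}
Let $0\leqslant a<b\leqslant\omega$ be integers and let $y\in V_j[\omega]$. Then
\[
\|\ee^{(a)}\ff'^{(b)}y\|\geqslant k^{-C(1+a/(b-a))}\|y\|,
\]
where $C$ does not depend on $a$, $b$ or $\omega$.
\end{lemma}

\begin{proof}
The pairs $(\ee,\ff)$ and $(\ee',\ff')$ generate two copies of $\mathfrak{sl}_2$ with the same weight spaces. They are conjugate by an isometry, and $[\ee,\ee']=[\ff,\ff']=0$. By lemma~\ref{haar}(3), for either copy we may compute in a sum of symmetric powers at the cost of a factor $\approx1$. In a symmetric power, a divided power kills a weight vector if the target weight does not occur. Otherwise it multiplies the norm by the absolute value of a non-zero binomial coefficient, which is $\approx1$.

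We use only these properties. They are unchanged if we replace $(\ee,\ff,\ee',\ff')$ by $(\ff',\ee',\ff,\ee)$ and reverse all weights.

Put $s=b-a$ and $n=\omega-b$. Since $|2b-\omega|\leqslant\omega$, we can write $y=\ee'^{(n)}y_0$, where $y_0$ has weight $2b-\omega=b-n$. The vector $y_1=\ff'^{(b)}y_0$ has weight $-\omega$. A symmetric power contains the weight $\omega$ exactly when it contains $-\omega$, so $\|y_1\|\approx\|y\|$.

On a vector of weight $\nu$ we have the standard identity
\[
\ee'^{(n)}\ff'^{(b)}=\sum_l\binom{n-b+\nu}l\ff'^{(b-l)}\ee'^{(n-l)}.
\]
So $\ee'^{(n)}$ and $\ff'^{(b)}$ commute on $y_0$, and therefore
\begin{equation}\label{eq:descent}
\ee^{(a)}\ff'^{(b)}y=\ee'^{(n)}\ee^{(a)}y_1.
\end{equation}
The vector $\ee^{(a)}y_1$ has weight $2a-\omega$, and $\ee'^{(n)}$ takes it to weight $\omega-2s$.

Suppose that $a<s$. Then $|\omega-2s|\leqslant|2a-\omega|\leqslant\omega$. So neither operator on the right side of \eqref{eq:descent} kills anything, and that side has norm $\approx\|y\|$.

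Suppose that $a\geqslant s$. The operator $\ff'^{(a-s)}$ takes weight $2a-\omega$ to weight $-(\omega-2s)$. On this weight space it therefore kills the same summands as $\ee'^{(n)}$. Hence
\[
\|\ee^{(a)}\ff'^{(b)}y\|\approx\|\ff'^{(a-s)}\ee^{(a)}y_1\|.
\]
By the symmetry above, the right side is an instance of the same problem, with $(a,b,\omega)$ replaced by $(a-s,a,\omega)$. After $\lfloor a/s\rfloor$ such steps we reach the first case. Each step costs at most a fixed power of $k$.
\end{proof}

\end{document}
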